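\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Golden ratio hardness for scheduling with rank three processing times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study makespan minimization on unrelated machines when the matrix of processing times has rank three. This is the smallest rank for which the problem is known to be APX-hard. The best known lower bound on its approximation ratio is $3/2$, the classical bound for matrices of arbitrary rank. We show that $3/2$ is not the answer: unless $\mathrm{FPT}=\mathrm{W}[1]$, no polynomial time algorithm approximates rank 3 scheduling within $\varphi-\epsilon$, where $\varphi=(1+\sqrt5)/2\approx1.618$ is the golden ratio. The proof draws a hard arborescence problem in the plane. Its crossings leak in one direction only, and a counting argument shows that the leaks are useless.

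\medskip\noindent{\bf Keywords.} Complexity, Inapproximability, Scheduling, Low rank
\end{abstract}

\section{Introduction}

In unrelated machine scheduling, job $j$ takes time $p_{ij}$ on machine $i$, and we seek an assignment of jobs to machines that minimizes the largest load. Bhaskara et al.~\cite{BKTW} proposed to classify this problem by the rank of the matrix $(p_{ij})$. In $LRS(D)$ each machine has a nonnegative $D$-dimensional \emph{speed vector}, each job has a nonnegative $D$-dimensional \emph{size vector}, and $p_{ij}$ is the inner product of the two.

Rank one is related machine scheduling, which has a PTAS by Hochbaum and Shmoys~\cite{HS}. For arbitrary rank, Lenstra, Shmoys and Tardos~\cite{LST} gave a $2$-approximation and showed that every ratio below $3/2$ is NP-hard.

Work on fixed ranks has consisted largely of moving the bound $3/2$ downwards. Bhaskara et al.~\cite{BKTW} obtained it for rank 7, and gave a quasi-polynomial approximation scheme for rank 2. Chen, Ye and Zhang~\cite{CYZ} obtained it for rank 4 and proved that rank 3 is APX-hard (see also~\cite{CMYZ}). Maack, Pukrop and Rasmussen~\cite{MPR} finally obtained $3/2$ for rank 3. A recent preprint~\cite{Bar} proves new inapproximability results for the unrestricted problem by way of arborescence problems. To our knowledge, nothing so far excludes a $3/2$-approximation for rank 3. We exclude it.

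\begin{theorem}\label{th:main}
Let $\varphi=(1+\sqrt5)/2$. For every $\epsilon>0$, there is no polynomial time $(\varphi-\epsilon)$-approximation algorithm for $LRS(3)$, unless $\mathrm{FPT}=\mathrm{W}[1]$.
\end{theorem}

The assumption says that $k$-Clique cannot be solved in time $f(k)n^{O(1)}$ for any computable $f$~\cite{DF}. It is stronger than $\mathrm{P}\ne\mathrm{NP}$. We do not determine the exact threshold for rank 3, which now lies between $\varphi$ and $2$.

The obstacle in rank 3 is that speed vectors are, up to scaling, points in the plane, so a reduction has to let chains of displaced jobs cross each other. We give a crossing at which one chain can divert into the other, but not conversely. For makespan $c$ it works when $1+1/c\ge c$, and this is the source of the golden ratio. We then arrange that every diversion leads one level \emph{back} in a branching process. A diverted job branches once more than it should, and there are too few free machines for this to happen often.

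Several ingredients come from earlier work. The problem in Section~\ref{sec:tree} is a layered version of the max-min degree arborescence problem of Bateni, Charikar and Guruswami~\cite{BCG}. Its connection with fair allocation and makespan is developed in~\cite{CCK,BLMRS,Bam}, and hardness of approximation for it is proved in~\cite{Bar}. We need instances with exactly as many leaves as a full solution uses, so we give our own reduction. Its consistency test by an error-correcting code follows Karthik, Laekhanukit and Manurangsi~\cite{KLM}. Vectors with exponentially growing coordinates are used in~\cite{BKTW,CYZ}, and our triangles are in the spirit of Schnyder's representation of planar graphs in three coordinates~\cite{Sch}.

\section{A variation of the arborescence problem}\label{sec:tree}

A \emph{branching system} consists of integers $d$ and $N$, finite sets $B_1,\dots,B_d$ of \emph{blocks}, and lists of blocks as follows.
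\begin{itemize}
\item Nodes: $V_0$ contains a single node, the root. For $1\le t\le d$ the nodes of level $t$ are $V_t=B_t\times[N]$. We say that $(b,g)$ is a node of block $b$.
\item Lists: every node $v\in V_{t-1}$, $1\le t\le d$, has a list $\Gamma(v)\subseteq B_t$.
\end{itemize}
For $0<\delta\le1$, a \emph{$\delta$-tree} consists of sets $S_t\subseteq V_t$ with $S_0=V_0$ such that the following holds for $1\le t\le d$. Every $v\in S_{t-1}$ chooses a block $b(v)\in\Gamma(v)$ and at least $\delta N$ nodes of this block as its children, and $S_t$ is the disjoint union of these sets of children. The nodes of $S_d$ are the leaves.

\begin{theorem}\label{th:tree}
Given a graph $G$ with $n$ vertices and an integer $k\ge3$, one can construct in time $f(k)n^{O(1)}$, with $f$ computable, a branching system such that
\begin{itemize}
\item $|V_d|=N^d$ and $N>3\cdot6^d$;
\item if $G$ has a clique of size $k$, the system has a $1$-tree;
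\item otherwise the system has no $\frac16$-tree.
\end{itemize}
\end{theorem}

\begin{proof}
We may assume that $G$ has an edge. Let $E$ be the set of ordered pairs of adjacent vertices. Let $\kappa=\binom k2$, list the two-element subsets of $[k]$ as $\{i_t,j_t\}$ for $t=1,\dots,\kappa$, and put $d=\kappa+2$.

\medskip\noindent\textbf{A code.}
Let $\Sigma$ be an alphabet of size $2^{24}$ and let $L=\lceil\log_2n\rceil$. The number of words in $\Sigma^L$ that agree with a given word in more than $L/12$ positions is at most
$2^L|\Sigma|^{L-L/12}=|\Sigma|^L/2^L$.
Hence we can greedily give every vertex $w$ a word $C(w)\in\Sigma^L$ so that the words of distinct vertices agree in at most $L/12$ positions. This takes time $n^{O(1)}$.

\medskip\noindent\textbf{Matrices.}
Let $r=|\Sigma|\lceil\sqrt L\,\rceil$. Since $r^2\ge L|\Sigma|^2$, we can give every triple $(s,h,h')\in[L]\times\Sigma^2$ its own cell of an $r\times r$ matrix. For $e=(w,w')\in E$, let $M_e$ have the entry $1$ in the cells of the triples $(s,C(w)_s,C(w')_s)$, $s\in[L]$, and the entry $0$ elsewhere. Put
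\[
q=3\kappa\,|\Sigma|^k\,6^d L,\qquad Q=\mathbb Z_q^{\,r},\qquad N=|Q|=q^r,
\]
and identify $[N]$ with $Q$.

To \emph{open} a pair $(\xi,\eta)\in Q^2$ at the cell $(\mu,\nu)$ means to form the vector obtained from $\xi$ by replacing $\xi_\nu$ with $\eta_\mu$. Consider the map that sends $\xi\in Q$ to the opening of $(\xi,M_e\xi)$ at $(\mu,\nu)$. It has the following property.
\begin{itemize}
\item[$(*)$] If the $(\mu,\nu)$ entry of $M_e$ is $1$, the map is a bijection of $Q$. If the entry is $0$, the map takes at most $N/q$ values.
\end{itemize}
Indeed, in the first case the map adds to $\xi_\nu$ a function of the other coordinates. In the second case its value does not depend on $\xi_\nu$.

\medskip\noindent\textbf{The system.}
A node of level $t\le\kappa$ has a \emph{record} in $(Q^2)^t$. The record of the root is empty.
\begin{itemize}
\item For $1\le t\le\kappa$ let $B_t=(Q^2)^{t-1}\times E$. A node of level $t-1$ with record $\omega$ has the list $\{(\omega,e):e\in E\}$. The record of the node $((\omega,e),\xi)$ is $\omega$ followed by $(\xi,M_e\xi)$.
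\item Let $B_{\kappa+1}=(Q^2)^\kappa$. The list of a node of level $\kappa$ contains only its record.
\item Let $B_{\kappa+2}=Q^{\kappa+1}$. Consider a node $((\omega_1,\dots,\omega_\kappa),\sigma)$ of level $\kappa+1$, and let $s(\sigma)=1+(\sigma_1\bmod L)$. For every $h\in\Sigma^k$ its list contains the block $(\sigma,z_1,\dots,z_\kappa)$, where $z_t$ is the opening of $\omega_t$ at the cell of $(s(\sigma),h_{i_t},h_{j_t})$.
\end{itemize}
Since $L$ divides $q$, each position of $[L]$ equals $s(\sigma)$ for exactly $N/L$ values of $\sigma$.

We have $|V_d|=N^{\kappa+2}=N^d$ and $N\ge q>3\cdot 6^d$. Every level has at most $n^2N^{2\kappa+1}$ nodes. Moreover $(2\kappa+1)\log_2N\le A(k)\sqrt L\log_2(2L)$ for a computable function $A$, and the right side is at most $L$ plus a computable function of $k$. The bound on the running time follows.

\medskip\noindent\textbf{Completeness.}
Let $w_1,\dots,w_k$ be a clique and put $e_t=(w_{i_t},w_{j_t})$. For $t\le\kappa$, every tree node of level $t-1$ chooses the block with edge $e_t$. Tree nodes of level $\kappa$ choose their only block. A tree node $(\omega,\sigma)$ of level $\kappa+1$ chooses the block given by $h_i=C(w_i)_{s(\sigma)}$, $i\in[k]$. Each takes all $N$ nodes of its block as children.

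For $t\le\kappa$, a tree node of level $t$ is determined by the vectors $\xi_1,\dots,\xi_t$ on its path, and these appear in its record. Hence distinct tree nodes of level $t$ choose distinct blocks. At level $\kappa+1$ all opened cells have the entry $1$. By $(*)$, the chosen block $(\sigma,z_1,\dots,z_\kappa)$ determines $\sigma,\xi_1,\dots,\xi_\kappa$. So these blocks are distinct as well, and we have a $1$-tree.

\medskip\noindent\textbf{Soundness.}
Suppose that $G$ has no $k$-clique and that there is a $\frac16$-tree. The path to a tree node of level $\kappa$ or $\kappa+1$ determines edges $e_1,\dots,e_\kappa$, where $e_t$ is the edge in the block chosen at level $t-1$. For each tree node $(\omega,\sigma)$ of level $\kappa+1$, fix a word $h$ that gives its chosen block. We say that the node \emph{fails at $t$} if $M_{e_t}$ has the entry $0$ in the cell of $(s(\sigma),h_{i_t},h_{j_t})$. We count the leaves whose parent fails at some $t$.

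Consider a tree node of level $\kappa$. Its edge $e_t$ assigns vertices to the indices $i_t$ and $j_t$. As there is no clique, two of its edges assign different vertices $w\ne w'$ to the same index $i$. There are at most $N/12$ values of $\sigma$ with $C(w)_{s(\sigma)}=C(w')_{s(\sigma)}$. For every other $\sigma$, the symbol $h_i$ differs from one of these two symbols, so the corresponding child fails. Thus at least $N/6-N/12=N/12$ children fail, and the number of leaves that we count is at least
\begin{equation}\label{eq:lower}
\Big(\frac N6\Big)^{\kappa}\cdot\frac N{12}\cdot\frac N6=\frac{N^d}{2\cdot6^d}.
\end{equation}

For an upper bound, fix $t$ and consider a leaf $((\sigma,z_1,\dots,z_\kappa),g)$ whose parent fails at $t$. There are at most $N^{t-1}$ possibilities for its ancestor of level $t-1$, and this ancestor determines $\omega_1,\dots,\omega_{t-1}$ and $e_t$. There are at most $N|\Sigma|^k$ possibilities for $\sigma$ and $h$. Once these are fixed, $z_1,\dots,z_{t-1}$ are determined, and by $(*)$ there are at most $N/q$ possibilities for $z_t$. There are $N^{\kappa-t+1}$ possibilities for $z_{t+1},\dots,z_\kappa,g$. Multiplying and summing over $t$, we count at most
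\[
\frac{\kappa|\Sigma|^kN^d}{q}\le\frac{N^d}{3\cdot6^d}
\]
leaves. This contradicts~\eqref{eq:lower}.
\end{proof}

\section{Factor $\varphi$ hardness for rank 3 scheduling}

Fix a rational number $c$ with $3/2<c<\varphi$. We use that
\[
1+1/c>c\qquad\text{and}\qquad 2-c>1/3 .
\]
Let a branching system with $|V_d|=N^d$ and $N>3\cdot6^d$ be given, and let $Z\ge3$ be an integer. We construct an instance of $LRS(3)$ with the following two properties. If the system has a $1$-tree, there is a schedule of makespan at most $1+6N/Z$. If there is a schedule of makespan less than $c$, the system has a $\frac16$-tree.

\subsection{Construction of the scheduling instance}

\noindent\textbf{Vectors.}
A machine is specified by a point $(x,y)\in\mathbb Z^2$ and a \emph{slowness} $\lambda\in\{1,c\}$. A job is specified by a triangle
\[
\Delta(X,Y,\ell)=\{(x,y):x\le X,\ y\le Y,\ x+y\ge X+Y-\ell\}
\]
with integers $X,Y$ and $\ell\ge0$, together with \emph{weights} $\alpha,\beta,\gamma\in[0,2]$. The weights belong to the right side $x=X$, the top side $y=Y$ and the diagonal side $x+y=X+Y-\ell$, in this order. The speed vector of the machine and the size vector of the job are
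\[
\lambda\,\big(Z^{2x},\ Z^{2y},\ Z^{-2(x+y)}\big)
\]
and
\[
\Big((\alpha+\tfrac1Z)Z^{-2X},\ (\beta+\tfrac1Z)Z^{-2Y},\ (\gamma+\tfrac1Z)Z^{2(X+Y-\ell)}\Big).
\]
If the machine lies in the triangle, the \emph{nominal time} of the job on it is $\lambda$ times the total weight of the sides that contain the machine. Otherwise the nominal time is $\infty$.

\begin{lemma}\label{le:nominal}
If the nominal time $\bar p$ is finite, the processing time lies in $[\bar p,\bar p+6/Z]$. Otherwise the processing time is at least $Z$.
\end{lemma}

\begin{proof}
The inner product is $\lambda$ times
\[
(\alpha+\tfrac1Z)Z^{2(x-X)}+(\beta+\tfrac1Z)Z^{2(y-Y)}+(\gamma+\tfrac1Z)Z^{2(X+Y-\ell-x-y)} .
\]
Outside the triangle some exponent is at least $2$, so that term is at least $Z$. Inside the triangle, a side containing the machine contributes its weight plus $1/Z$, and any other side contributes at most $3/Z^2\le1/Z$. Finally, $\lambda<2$.
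\end{proof}

From now on we work with nominal times.

\medskip\noindent\textbf{Wires.}
Put $H_t=10(N+2)^{d-t}$ for $0\le t\le d$, so that $H_{t-1}=(N+2)H_t$. We define intervals of integers by
\[
I_0=[0,3H_0],\qquad I_t=[o_t,\ o_t+|B_t|H_{t-1}+10]\quad(1\le t\le d),
\]
where $o_1=0$ and $I_{t+2}$ starts at the integer following the end of $I_t$. Let $I_{-1}=I_{d+1}=\emptyset$.

Number the blocks of level $t$ as $b=1,\dots,|B_t|$ and put $X_b=o_t+bH_{t-1}$. The \emph{coordinate} of the node $(b,g)\in V_t$ is $X_b-gH_t$, and the coordinate of the root is $2H_0$. Coordinates of level $t$ differ by at least $H_t$. They lie at least $2H_t$ above the lower end of $I_t$ and at least $10$ below its upper end.

Every node $v\in V_t$ has a \emph{wire} of level $t$. If $t$ is odd, the wire is vertical: $x$ is the coordinate of $v$, and $y$ runs upwards through $I_{t-1}$ and then through $I_{t+1}$. If $t$ is even, the wire is horizontal and runs to the right, with the roles of $x$ and $y$ exchanged.

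Let $R_t=I_t\times I_{t-1}$ for odd $t$ and $R_t=I_{t-1}\times I_t$ for even $t$. These rectangles are disjoint. A wire of level $t$ passes first through $R_t$ and then through $R_{t+1}$, where these exist. Wires meet only as follows: inside $R_t$, every wire of level $t-1$ crosses every wire of level $t$.

\medskip\noindent\textbf{Machines.}
We put a machine on every integer point of every wire, and then modify each $R_t$. We describe the modifications, and later the jobs, for odd $t$. For even $t$ one exchanges $x$ and $y$. This maps our triangles to triangles of the same kind and exchanges the right side with the top side.

Let $v\in V_{t-1}$ have coordinate $y$.
\begin{itemize}
\item \emph{Crossings.} Suppose that the wire of $v$ crosses a wire of level $t$ at $(X,y)$. The machine at $(X,y)$ is called a \emph{crossing machine}, and we regard it as part of the wire of $v$ only. We remove the machine at $(X-1,y)$. The machines at $(X,y-1)$ and $(X,y+1)$ get slowness $c$.
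\item \emph{Cells.} For every $b\in B_t$ let $T(v,b)=\Delta(X_b,\,y-3,\,(N+1)H_t)$. Each of the $N$ wires of block $b$ meets the diagonal side of this triangle in an \emph{entry machine} and the top side in an \emph{exit machine}. None of these is a corner. We remove the machines strictly between each entry and its exit.
\item \emph{Amplifiers.} For every $b\in B_t$ we add the \emph{amplifier} $A(v,b)$ at $(X_b,y-4)$, on the right side of $T(v,b)$. We also add a \emph{branch} of four machines $(X_b+1,y-1),\dots,(X_b+1,y-4)$. The branch is directed downwards and leads to $A(v,b)$.
\end{itemize}
All other machines have slowness $1$. The last machine of a wire of level $d$ is a \emph{sink}. There are $N^d$ sinks.

\medskip\noindent\textbf{Jobs.}
Every job except the root job, defined below, has a \emph{home} machine. An amplifier is the home of $N$ jobs, a sink is the home of none, and every other machine is the home of exactly one job. Table~\ref{ta:jobs} lists the jobs at crossings and cells.

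\begin{table}[!hbt]
\centering
\caption{Jobs at a crossing $(X,y)$ and at a cell $T(v,b)$}\label{ta:jobs}
\smallskip
\begin{tabular}{|l|l|l|l|}
\hline
Job & Home & Triangle & $(\alpha,\beta,\gamma)$\\
\hline
bridge job & $(X-2,y)$ & $\Delta(X,y,2)$ & $(1,0,1)$\\
tunnel job & $(X,y-1)$ & $\Delta(X,y+2,4)$ & $(1/c,2,2)$\\
$N$ entry jobs & one on each entry & $T(v,b)$ & $(2,1,1)$\\
$N$ amplifier jobs & $A(v,b)$ & $T(v,b)$ & $(1/N,1,2)$\\
fork job, if $b\in\Gamma(v)$ & $(X_b,y)$ & $\Delta(X_b+1,y,1)$ & $(\frac12,\frac12,\frac12)$\\
\hline
\end{tabular}
\end{table}

The last machine of a wire of level less than $d$ is the home of a \emph{stop job}. Its triangle is the single point of that machine, and its weights are $(1,0,0)$. The \emph{root job} is defined in the same way at the first machine of the wire of the root, but it has no home.

Each remaining machine $P$ that needs a job is horizontally or vertically adjacent to its successor $P'$ on its wire or branch. It is the home of a \emph{step job}, defined as follows. The points $P$ and $P'$ are two corners of a triangle with $\ell=1$, and we use this triangle. The side through both points gets weight $0$. The other side through $P$ gets weight $1/\lambda_P$, and the other side through $P'$ gets weight $1/\lambda_{P'}$.

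This completes the construction. Since $(N+2)^d\le|V_d|^2$, all coordinates, and hence the numbers of machines and jobs, are polynomial in the size of the branching system. The vectors can therefore be written down in time polynomial in this size and in $\log Z$.

We call a machine \emph{allowed} for a job if the nominal time is less than $c$.

\begin{lemma}\label{le:allowed}
The allowed machines and their nominal times are exactly those of Table~\ref{ta:allowed}.
\end{lemma}

\begin{table}[!hbt]
\centering
\caption{Allowed machines}\label{ta:allowed}
\smallskip
\begin{tabular}{|l|l|l|}
\hline
Job & Nominal time $1$ & Nominal time below $1$\\
\hline
step job & its home and the successor & \\
fork job & $(X_b,y)$, $(X_b+1,y)$, $(X_b+1,y-1)$ & \\
bridge job & $(X-2,y)$, $(X,y)$ & \\
tunnel job & $(X,y-1)$, $(X,y+1)$ & $1/c$ on $(X,y)$\\
entry job & all entries and exits of its cell & \\
amplifier job & all exits of its cell & $1/N$ on its home\\
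stop job, root job & the machine in its triangle & \\
\hline
\end{tabular}
\end{table}

\begin{proof}
The claim is clear for stop jobs and the root job. A triangle with $\ell=1$ contains three integer points, and each lies on two sides. So a fork job has time $1$ on all three, and a step job has time $1$ on $P$ and $P'$. At most one of $P,P'$ has slowness $c$. Hence a machine at the third corner gives the step job time at least $1+1/c>c$.

Consider a crossing $(X,y)$. Parallel wires are at least $10$ apart. Branches and amplifiers are at horizontal distance at least $10$ from the wires of level $t$. So the triangle of the tunnel job contains exactly six machines, namely $(X-2,y)$ and $(X,y-2),\dots,(X,y+2)$. The times on them are as follows.
\begin{center}
\begin{tabular}{|l|c|c|c|c|c|c|}
\hline
 & $(X{-}2,y)$ & $(X,y{-}2)$ & $(X,y{-}1)$ & $(X,y)$ & $(X,y{+}1)$ & $(X,y{+}2)$\\
\hline
bridge & $1$ & $2$ & $c$ & $1$ & $\infty$ & $\infty$\\
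tunnel & $2$ & $2+1/c$ & $1$ & $1/c$ & $1$ & $2+1/c$\\
\hline
\end{tabular}
\end{center}
The triangle of the bridge job lies inside that of the tunnel job, so it contains no further machine.

Finally consider a cell $T(v,b)$, where $v$ has coordinate $y$. Its points have first coordinate in $[X_b-H_{t-1}+H_t,\,X_b]$ and second coordinate in $[y-H_{t-1}+7,\,y-3]$. Thus it lies in $R_t$ and misses all horizontal wires, all branches, all machines of slowness $c$, and the wires and amplifiers of other blocks and cells. The machines in it are its entries, its exits and its amplifier. Each of them lies on exactly one side, so the times can be read off from the weights.
\end{proof}

\subsection{From trees to scheduling}

Suppose that the system has a $1$-tree. Distinct tree nodes then choose distinct blocks. We start with every job at home and the root job on its machine, and we move jobs along one path for each tree node $v$.

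The path of the root starts at the first machine of its wire. If $v$ is a node of block $b$ with parent $u$, its path starts at the exit of $T(u,b)$ that lies on the wire of $v$. We move one of the $N$ jobs of $A(u,b)$ to this exit.

The path then follows the wire of $v$. If $v$ has level $d$, it ends at the sink. Otherwise it turns into the branch of $A(v,b(v))$ and ends at this amplifier; the required fork job exists because $b(v)\in\Gamma(v)$. For every machine of the path except the last, we move the job whose home it is to the next machine of the path. By Lemma~\ref{le:allowed}, every moved job has nominal time $1$ on its new machine.

The paths are disjoint, because they use different wires and each crossing machine belongs to only one wire. An amplifier that receives a job sends away all $N$ of its own. So every machine ends up empty, or with one job of nominal time $1$, or with $N$ jobs of nominal time $1/N$. By Lemma~\ref{le:nominal} the makespan is at most $1+6N/Z$.

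\subsection{From scheduling to trees}

\begin{theorem}\label{th:sound}
If the instance has a schedule of makespan less than $c$, the branching system has a $\frac16$-tree.
\end{theorem}

Fix such a schedule. By Lemma~\ref{le:nominal}, every job is on an allowed machine and every machine has nominal load less than $c$. A job is a \emph{guest} if it is not on its home. In particular the root job is a guest. Let $K=\lceil N/3\rceil$.

\begin{lemma}\label{le:one}
A machine that is not an amplifier holds at most one job. An amplifier holds at most one guest, and if it holds one, at least $K$ of its own jobs are guests elsewhere.
\end{lemma}

\begin{proof}
On a machine that is not an amplifier, all allowed jobs have time $1$, except that a crossing machine has one allowed job of time $1/c$. Two jobs would give load at least $1+1/c>c$.

The only possible guest of an amplifier is the step job at the end of its branch, which has time $1$. If it is present, the amplifier keeps fewer than $(c-1)N$ of its own jobs. So more than $(2-c)N>N/3$ of them are elsewhere.
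\end{proof}

We now follow displaced jobs. Start with the root job, or with an amplifier job that is a guest, and go to the machine that holds it. If this machine is an amplifier or a sink, stop. Otherwise, by Lemma~\ref{le:one}, the job whose home it is must be a guest on another machine, and we continue with that job. We call the resulting sequence of machines a \emph{chain}.

Every machine holds at most one guest and every job has at most one home. So a chain can be traced backwards uniquely from any of its machines. It follows that no chain repeats a machine, that every chain ends at an amplifier or a sink, and that chains started by different jobs are disjoint.

We arrange some of the chains in a tree $\mathcal T$. Its root is the chain of the root job. If a chain of $\mathcal T$ ends at an amplifier, we choose $K$ chains started by jobs of this amplifier as its children. They exist by Lemma~\ref{le:one}. Since an amplifier is the end of at most one chain, $\mathcal T$ is a finite tree. Its leaves end at distinct sinks, so it has at most $N^d$ leaves.

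An amplifier in $R_t$ has \emph{level} $t$. A chain is \emph{leaky} if it uses a tunnel job that is scheduled on a crossing machine, and \emph{clean} otherwise. The chain of the root job is clean, since the wire of the root has no tunnel jobs.

\begin{lemma}\label{le:chain}
Consider a chain started by a job of the level $t$ amplifier $A(u,b)$.
\begin{itemize}
\item If the chain is clean, it contains the last machine in $R_t$ of the wire of some node $v$ of block $b$. For $t=d$ it ends at the sink of $v$. For $t<d$ it ends at an amplifier $A(v,b')$ with $b'\in\Gamma(v)$.
\item If the chain is leaky, it ends at an amplifier of level $t$.
\end{itemize}
The chain of the root job ends at an amplifier $A(v,b')$, where $v$ is the root and $b'\in\Gamma(v)$.
\end{lemma}

\begin{proof}
We use Table~\ref{ta:allowed}. The chain starts on a wire of block $b$ in $R_t$. Inside $R_t$, an entry job can take it to another wire of the same block, and a tunnel job can take it to a crossing machine. All other jobs move it forward on its wire.

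Once a chain is on a wire of level $t'-1$ inside $R_{t'}$, it meets only step, bridge, fork and stop jobs. It therefore moves forward on that wire until it turns into a branch at a fork job. It must do so, because a stop job cannot leave its home. The branch leads to an amplifier of level $t'$ whose block is in the list of the node of the wire.

A clean chain reaches the end of $R_t$ on a wire of block $b$. If $t<d$, we apply the previous paragraph with $t'=t+1$. A leaky chain passes to a wire of level $t-1$ inside $R_t$, and we apply it with $t'=t$. For the chain of the root job we apply it with $t'=1$.
\end{proof}

We call $v$ the \emph{node} of the clean chain. Since chains are disjoint, different clean chains have different nodes.

The next lemma shows that leaks are rare. Consider the random walk that starts at the root of $\mathcal T$ and moves to a uniformly random child until it reaches a leaf.

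\begin{lemma}\label{le:rare}
The walk meets a leaky chain with probability less than $2^{-d}$.
\end{lemma}

\begin{proof}
Consider the amplifiers on the path from the root of $\mathcal T$ to a leaf. By Lemma~\ref{le:chain}, the first has level $1$, the last has level $d$, and the leaf itself is clean. From one amplifier to the next, the level rises by one if the chain between them is clean and stays the same if it is leaky.

Hence a path that contains a leaky chain has at least $d+1$ amplifiers, and the walk follows it with probability at most $K^{-(d+1)}$. There are at most $N^d$ leaves. The total probability of such paths is therefore at most
\[
\frac{N^d}{K^{d+1}}\le\frac{3^{d+1}}N<2^{-d},
\]
because $N>3\cdot6^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sound}]
Consider the chains of $\mathcal T$ whose proper ancestors are all clean. Such a chain has depth $t\le d$, and for $t\ge1$ it is started at an amplifier of level $t$. Call it \emph{good} if it is clean and either $t=d$ or at least half of its children are good.

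We claim that a walk started at a chain of depth $t$ that is not good meets a leaky chain with probability at least $2^{-(d-t)}$. This is clear if the chain itself is leaky. Otherwise $t<d$ and more than half of its children are not good, so the claim follows by downward induction on $t$.

By Lemma~\ref{le:rare}, the root of $\mathcal T$ is therefore good. Keep the chains that are good and have only good ancestors, and let $S_t$ be the set of nodes of the kept chains of depth $t$. For $t<d$, a kept chain with node $v$ ends at an amplifier $A(v,b)$ with $b\in\Gamma(v)$. It has at least $K/2\ge N/6$ kept children, and their nodes belong to block $b$. Different chains have different nodes, so the sets $S_t$ form a $\frac16$-tree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that $LRS(3)$ has a polynomial time $\rho$-approximation algorithm with $\rho<\varphi$. Fix a rational $c$ with $\max\{\rho,3/2\}<c<\varphi$. Given $G$ and $k\ge3$, we build the branching system of Theorem~\ref{th:tree}. From it we build the scheduling instance, choosing $Z=O(N)$ so that $\rho(1+6N/Z)<c$.

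If $G$ has a $k$-clique, the optimal makespan is at most $1+6N/Z$, so the algorithm returns a schedule of makespan less than $c$. If $G$ has no $k$-clique, then by Theorems~\ref{th:tree} and~\ref{th:sound} no such schedule exists. This decides $k$-Clique in time $f(k)n^{O(1)}$ for a computable $f$, and hence $\mathrm{FPT}=\mathrm{W}[1]$.
\end{proof}

\noindent\textbf{Remark.}
No other choice of vectors gives a crossing of this kind beyond $\varphi$. Let job $a$ take time at most $1$ on machines $i,i'$, and let job $b$ take time at most $1$ on machines $m,m'$. Suppose that the two connections cross, in the sense that the speed vectors satisfy
\[
\mu u_i+\mu'u_{i'}=\nu u_m+\nu'u_{m'}\ne0
\]
with nonnegative coefficients. Taking inner products with the two size vectors gives
\[
(\nu+\nu')\min\{p_{ma},p_{m'a}\}\le\mu+\mu',\qquad
(\mu+\mu')\min\{p_{ib},p_{i'b}\}\le\nu+\nu' .
\]
So if $b$ is kept off $i$ and $i'$ by processing times at least $c$, then $a$ takes time at most $1/c$ on $m$ or $m'$. For $c>\varphi$ we have $1+1/c<c$, so $a$ fits there on top of a load of $1$ and displaces nothing. This limits the gadget only. Whether $LRS(3)$ admits a polynomial time $\varphi$-approximation, or any constant ratio below $2$, remains open.

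\end{document}
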